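\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{remark}
\newtheorem{hypothesis}[proposition]{Hypothesis}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\Mh}{\mathcal M^{\mathrm h}_{\mathrm s}}
\newcommand{\Mc}{\mathcal M^{\mathrm{hCob}}_{\mathrm s}}
\newcommand{\Mq}{\mathcal M^{\mathrm h}_{\mathrm s,\mathrm{hCob}}}
\newcommand{\she}{\simeq_{\mathrm s}}
\newcommand{\ol}{\overline}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\hAut}{hAut}
\DeclareMathOperator{\Aut}{Aut}
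\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{Infinitely many simple homotopy types of smooth 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct infinitely many closed smooth $4$-manifolds that are smoothly $h$-cobordant, no two of which are simple homotopy equivalent. Nagy, Nicholson and Powell had obtained such families smoothly in even dimensions at least six, but only topologically in dimension four.

The method is to stabilise by a manifold $D$ with free abelian fundamental group in place of $S^2\times S^2$. Copies of $D$ make smoothing, surgery and the realisation of Whitehead torsion possible, and yet they can be cancelled from simple homotopy equivalences. This determines the smooth simple homotopy manifold sets of every closed orientable smooth $4$-manifold after stabilisation. Using instantons, we also show that without stabilisation the realisation part of the $s$-cobordism theorem is false for compact smooth $4$-manifolds.
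\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and main results}

Lens spaces show that homotopy equivalent closed manifolds of odd dimension need not be simple homotopy equivalent \cite{Co73}. The even dimensional case was settled by Nagy, Nicholson and Powell \cite[Theorem A]{NNP}. For each even $n\geq4$ they found a homotopy type containing infinitely many simple homotopy types of closed orientable $n$-manifolds. Their manifolds are smooth when $n\geq 6$. When $n=4$ the construction uses Freedman's work, and produces only topological manifolds.

Pairs of smooth $4$-dimensional examples have been found since. They come from a criterion of Kasprowski--Nicholson--Vesel\'a \cite[Theorem C]{KNV} together with a computation of Hambleton--\"Unl\"u \cite{HU}, and Kasprowski--Nicholson \cite{KN} have given such pairs with finite fundamental group. These manifolds are distinguished by invariants of stable diffeomorphism, so they are not $h$-cobordant. Such invariants cannot detect an infinite family, because a homotopy type of orientable $4$-manifolds meets only finitely many stable diffeomorphism classes (see \cite[Theorem A]{KNV} and the remark following it).

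Our first result supplies the infinite family. For $d\geq4$, let $D=D_d$ be the boundary of a spin $5$-dimensional thickening of the $2$-skeleton of the $d$-torus (see Section~\ref{ss:D}). This is a closed smooth $4$-manifold with fundamental group $\Z^d$. For a $4$-manifold $M$, write
\[ M_k:=M\,\#\,kD. \]

\begin{thmx}\label{thm:A}
There is an infinite collection of closed, connected, stably parallelisable, smooth $4$-manifolds that are smoothly $h$-cobordant, and hence homotopy equivalent, but no two of which are simple homotopy equivalent.

More precisely, let $M=S^1\times L$, where $L$ is a $3$-dimensional lens space such that $|\pi_1(L)|$ is not square-free. For all sufficiently large $k$, the smooth $h$-cobordism class of $M_k$ contains infinitely many simple homotopy types.
\end{thmx}

Thus \cite[Theorem A]{NNP} holds with smooth manifolds in every even dimension $n\geq4$. The next theorem records the two properties of $D$ that explain this. It involves the following condition on $d$, which holds whenever $d>b_1(M)$ and so excludes no manifold $M$. For $S^1\times L$ one can take $d=4$.

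\begin{hypothesis}\label{hyp}
The integer $d\geq4$ is chosen so that $\Z^d$ is not a free factor of $\pi_1(M)$.
\end{hypothesis}

\begin{thmx}\label{thm:B}
Let $M$ and $N$ be closed orientable topological $4$-manifolds.
\begin{enumerate}
\item[(a)] If the Kirby--Siebenmann invariant of $N$ vanishes, then $N_k$ is smoothable for all large $k$.
\item[(b)] Assume Hypothesis~\ref{hyp}, and let $k\geq0$. Then $N_k\simeq M_k$ if and only if $N\simeq M$, and $N_k\she M_k$ if and only if $N\she M$.
\end{enumerate}
\end{thmx}

Here $\she$ denotes simple homotopy equivalence. The $4$-manifolds of \cite{NNP} are spin with signature zero, so Theorem~\ref{thm:B} turns any finite number of them into smooth examples. Theorem~\ref{thm:A} needs a further argument, since one value of $k$ must serve infinitely many manifolds.

\subsection{Smooth simple homotopy manifold sets}\label{ss:sets}

We use the notation of \cite{NNP}, in the smooth category. Let $M$ be a closed orientable smooth $4$-manifold with fundamental group $G$. Let $\Mh(M)$ be the set of smooth manifolds homotopy equivalent to $M$, modulo $\she$. Let $\Mc(M)$ be the subset represented by manifolds smoothly $h$-cobordant to $M$, and let $\Mq(M)$ be the quotient of $\Mh(M)$ in which smoothly $h$-cobordant manifolds are also identified. Put
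\[ \mathcal J_4(G)=\{x\in\Wh(G)\mid \ol x=-x\},\qquad \mathcal I_4(G)=\{x-\ol x\mid x\in \Wh(G)\}, \]
and consider the maps
\[ \mathcal J_4(G)\xrightarrow{\ \pi\ }\mathcal J_4(G)/\mathcal I_4(G)\xrightarrow{\ \varrho\ }L_4^{\mathrm s}(\Z G)\xleftarrow{\ \sigma_{\mathrm s}\ }[M,\mathrm{G/O}]. \]
These are the projection, the map in the Rothenberg sequence, and the surgery obstruction. The group $\hAut(M)$ of homotopy automorphisms acts on the set $\Wh(G)$ by $x\mapsto g_*x+\tau(g)$. Let $q$ be the map to the set of orbits.

In \cite[Theorem B]{NNP} the three manifold sets are computed in dimensions at least five, and for topological $4$-manifolds with good fundamental group. After stabilisation by $D$, the same answer holds smoothly and for every group.

\begin{thmx}\label{thm:C}
Let $M$ be a closed orientable smooth $4$-manifold with fundamental group $G$, and assume Hypothesis~\ref{hyp}. Taking colimits along $N\mapsto N\#D$, Whitehead torsion gives bijections
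\begin{align*}
\colim_k\Mc(M_k)&\cong q(\mathcal I_4(G)),\\
\colim_k\Mh(M_k)&\cong(\varrho\pi)^{-1}(\im\sigma_{\mathrm s})/\hAut(M),\\
\colim_k\Mq(M_k)&\cong\varrho^{-1}(\im\sigma_{\mathrm s})/\hAut(M).
\end{align*}
In the first two colimits all the maps are injective.
\end{thmx}

The right hand sides involve only the unstabilised manifold, so the computations of \cite{NNP} apply.

\begin{corollary}\label{cor:lens}
Let $M=S^1\times L$, where $L$ is a $3$-dimensional lens space with $\pi_1(L)\cong C_m$ and $m\geq2$. For all large $k$, the smooth manifold sets $\Mh(M_k)$ and $\Mc(M_k)$ have the same cardinalities as the corresponding topological manifold sets of $M$. In particular $\Mh(M_k)$ is then infinite exactly when $m$ is not square-free, and is a single point exactly when $m\in\{2,3,5,6,7,10,11,13,14,17,19\}$.
\end{corollary}

\subsection{The torsion of smooth $h$-cobordisms}

The manifolds in Theorem~\ref{thm:A} come from the following realisation theorem. Its essential feature is that $k$ depends on neither $M$ nor $\theta$.

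\begin{thmx}\label{thm:D}
Let $G$ be a group and let $x\in\Wh(G)$. There is an integer $k(x)$ with the following property. For every $k\geq k(x)$, every compact orientable smooth $4$-manifold $M$, possibly with boundary, and every homomorphism $\theta\colon G\to\pi_1(M)$, there is a smooth $h$-cobordism $(W;M_k,N)$ with $\tau(W,M_k)=\theta_*x$.
\end{thmx}

One would like to take $k=0$. Whether every torsion is realised on every compact smooth $4$-manifold is the first question of Kupers--Powell \cite{KP}, who refer to Problem 4.18 of the K3 list and give positive answers in several cases. The answer in general is negative.

\begin{thmx}\label{thm:E}
Let $P$ be the Poincar\'e homology sphere. There is an element of $\Wh(\pi_1P)$ that is not the torsion of any smooth $h$-cobordism based on $P\times[0,1]$.
\end{thmx}

So the stabilisation in Theorem~\ref{thm:D} cannot be omitted. We do not decide whether it can be omitted for closed manifolds. In particular, we do not know whether Theorem~\ref{thm:A} holds with $k=0$.

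\subsection{Outline of the proof of Theorem~\ref{thm:A}}

Adding $1$-cells and $2$-cells to $M$ according to an invertible matrix gives the desired torsion, but may enlarge $\pi_1(M)$ by a perfect kernel. This difficulty was studied by Cohen \cite{Co77} and Rothaus \cite{Ro}, and related to $h$-cobordisms in \cite{KP}. Finitely many commutators kill the kernel. In the standard presentation of $\Z^d$, the relators $[z_1,z_2]$ and $[z_3,z_4]$ commute as a consequence of the other relators, and so each copy of $D$ lets us impose one commutator without adding a cell. This idea is adapted from Metzler \cite{Me}, who used free factors $C_2\times C_4$ to separate homotopy from simple homotopy for $2$-complexes; see also Lustig \cite{Lu}.

The construction is natural in the group. We apply it to one nonzero class in $NK_1(\Z C_m)$ and to the endomorphisms $t\mapsto t^n$ of $C_\infty\times C_m$. An argument of Farrell \cite{Fa} shows that this realises infinitely many torsions on a single $M_k$.

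It remains to show that stabilising has not created new homotopy automorphisms that absorb these torsions. Theorem~\ref{thm:cancel} says that every homotopy automorphism of $M_k$ acts on the Whitehead group in the same way as one of $M$. For $M=S^1\times L$ that action has finite orbits by \cite{NNP}.

\subsection*{Organisation of the paper}

Part~\ref{p:general} treats arbitrary $4$-manifolds and proves Theorems~\ref{thm:B}, \ref{thm:C} and~\ref{thm:D}. Part~\ref{p:examples} proves Theorem~\ref{thm:A}, Corollary~\ref{cor:lens} and Theorem~\ref{thm:E}. The proof of Theorem~\ref{thm:A} uses only Sections~\ref{s:prelim}, \ref{s:cancel}, \ref{ss:hcob} and~\ref{s:lens}.

\subsection*{Conventions}

Manifolds are connected and oriented, and are closed unless indicated otherwise. Homotopy equivalences may reverse orientation. An $h$-cobordism between manifolds with boundary is a product along the boundary. We write $M^\circ$ for the complement of an open ball in $M$. Topological manifolds carry the canonical simple homotopy type of a compact ANR, for which the composition and sum formulae hold \cite{Ch}. In torsion calculations we therefore replace $M^\circ$ by a finite complex, relative to its boundary.

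\part{General results}\label{p:general}

\section{Preliminaries}\label{s:prelim}

\subsection{Whitehead torsion}\label{ss:torsion}

We use the following facts about closed $4$-manifolds, none of which restricts the category or the fundamental group \cite[Sections 2.5 and 4.1]{NNP}. Let $G=\pi_1(M)$.
\begin{enumerate}
\item[(T1)] The torsion of a homotopy equivalence $N\to M$ lies in $\mathcal J_4(G)$.
\item[(T2)] If $(W;M,N)$ is an $h$-cobordism and $\tau(W,M)=x$, then $\tau(W,N)=\ol x$, and the induced map $N\to M$ has torsion $\ol x-x$. This also holds relative to a boundary.
\item[(T3)] If $N\simeq M$, the torsions of all homotopy equivalences $N\to M$ form one orbit $t_M(N)$ of $\hAut(M)$. We have $t_M(N)=t_M(N')$ if and only if $N\she N'$.
\end{enumerate}

\subsection{The manifold $D$}\label{ss:D}

Let $K$ be the $2$-skeleton of the $d$-torus, that is, the complex of the presentation $\langle z_1,\dots,z_d\mid[z_i,z_j],\ i<j\rangle$. Let $\Sigma$ be a torus with an open disc removed. Then $\Sigma\times\Sigma$ thickens the subcomplex
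\[ \langle z_1,z_2,z_3,z_4\mid[z_1,z_3],[z_1,z_4],[z_2,z_3],[z_2,z_4]\rangle . \]
Attach a handle for each remaining cell of $K$, with framings chosen so that the result $U$ is spin. Define
\[ V:=U\times[0,1],\qquad D:=\partial V. \]
Let $X$ be the $4$-manifold obtained from $B^4$ by attaching $0$-framed $2$-handles along the Borromean rings.

\begin{lemma}\label{lem:D}
\leavevmode
\begin{enumerate}
\item[(a)] The manifold $D$ is stably parallelisable and has an orientation-reversing diffeomorphism. The inclusion induces $\pi_1(D)\cong\pi_1(V)=\Z^d$.
\item[(b)] The group $H_*(D)$ is free abelian, and $H_2(D)\to H_2(\Z^d)$ is onto. Its kernel $F_0$ is Poincar\'e dual to the image of $H^2(\Z^d)\to H^2(D)$. Cup products vanish on this image.
\item[(c)] The manifold $X$ embeds smoothly in $D$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The manifold $V$ is spin and has a $2$-dimensional spine, so it is parallelisable. It is built on $D$ with handles of index at least three. Reflection of $[0,1]$ reverses the orientation of $D$.

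(b) Since $H_1(D)$ is torsion-free, duality shows that $H_*(D)$ is too. We have $H_2(V)=H_2(K)=H_2(\Z^d)$, and likewise for $H^2$. The composite $U\subset D\subset V$ is a homotopy equivalence, which gives surjectivity. The kernel is the image of $H_3(V,D)\cong H^2(V)$. Finally, $H^4(V)=0$.

(c) Regard $V$ as $\Sigma\times\Sigma\times[0,1]$ with $5$-dimensional handles attached. In the boundary of this product, the torus $T^2=\partial\Sigma\times\partial\Sigma\times\{\frac12\}$ has a neighbourhood $T^2\times B^2$. Its two factors represent $[z_1,z_2]$ and $[z_3,z_4]$. Homotopic links in a $4$-manifold are isotopic, so we may attach the handles for these two relators first, along disjoint push-offs of the factors in $T^2\times B^2$.

The standard Kirby diagram of $T^2\times B^2$ is the Borromean rings with two dotted components and one $0$-framed component. Surgery on our two circles, with suitable framings, replaces the dots by zeros and so gives $X$ \cite[Sections 4.6 and 5.4]{GS}. The framings do not matter, because the diffeomorphisms $(p,v)\mapsto(p,\chi(p)v)$, for $\chi\colon T^2\to SO(2)$, permute the four choices transitively. The other handles are attached along points and circles. By general position they miss the $2$-dimensional spine of $X$, and hence a copy of $X$.
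\end{proof}

Let $c\colon M_k\to M$ be the collapse map. We have $\pi_1(M_k)=G*B_1*\dots*B_k$, where $G=\pi_1(M)$ and $B_l\cong\Z^d$. The Whitehead group is additive under free products \cite{St}, and $\Wh(\Z^d)=0$ \cite{BHS}. Hence
\[ c_*\colon\Wh(\pi_1M_k)\to\Wh(G) \]
is an isomorphism of groups with involution. We use it to identify the two groups.

\begin{lemma}\label{lem:extend}
For every homotopy equivalence $g\colon N\to M$ of topological $4$-manifolds, there is a homotopy equivalence $g_k\colon N_k\to M_k$ with $cg_k\simeq gc$ and $\tau(g_k)=\tau(g)$.
\end{lemma}

\begin{proof}
As $g$ has degree $\pm1$, after a homotopy it maps $N^\circ$ to $M^\circ$ and is the identity or a reflection on the complementary ball \cite{Ep}. The restriction $N^\circ\to M^\circ$ is an isomorphism on $\pi_1$, and on $\Z G$-homology by the five lemma. It is therefore a homotopy equivalence. Extend it by a diffeomorphism of $(kD)^\circ$, using Lemma~\ref{lem:D}(a) in the case of a reflection. The sum formula gives $\tau(g_k)=\tau(g|_{N^\circ})=\tau(g)$.
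\end{proof}

\section{Cancelling $D$ from homotopy equivalences}\label{s:cancel}

The aim of this section is to prove a converse to Lemma~\ref{lem:extend}. The two statements together give Theorem~\ref{thm:B}(b).

\begin{theorem}\label{thm:cancel}
Let $M$ and $N$ be topological $4$-manifolds, and assume Hypothesis~\ref{hyp}. For every homotopy equivalence $f\colon N_k\to M_k$ there is a homotopy equivalence $g\colon N\to M$ such that $g_*c_*=c_*f_*$ on fundamental groups and $\tau(g)=\tau(f)$.
\end{theorem}

We put the chain map of $f$ in triangular form, in the spirit of the calculations for high dimensional doubles in \cite{NNP2}, and then realise one diagonal block by a map of spaces.

Write $\Pi=\pi_1(M_k)=G*B_1*\dots*B_k$ and $\Pi'=\pi_1(N_k)=G'*B_1'*\dots*B_k'$. Decompose $G$ and $G'$ into freely indecomposable factors. By the Kurosh subgroup theorem, $f_*$ matches the factors of $\Pi'$ other than $\Z$ bijectively with conjugates of the factors of $\Pi$ other than $\Z$. By Hypothesis~\ref{hyp}, the $B_l$ are the only factors of $\Pi$ isomorphic to $\Z^d$. After renumbering, we therefore have
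\begin{equation}\label{eq:kurosh}
f_*(B'_l)=\gamma_lB_l\gamma_l^{-1}\quad\text{for some }\gamma_l\in\Pi,
\end{equation}
and each factor of $G'$ other than $\Z$ maps into a conjugate of $G$. In particular $f_*$ induces an isomorphism between the quotients $G'$ and $G$, and we identify them in this way.

In the rest of this section, the chains, homology and cohomology of $M,N,M_k,N_k$ have coefficients in $\Lambda=\Z G$. Put $\Delta=(kD)^\circ$, so that $M_k=M^\circ\cup\Delta$ and $M=M^\circ\cup e^4$. The coefficients are constant on $\Delta$. Let
\[ Q=Q_1\oplus Q_2\oplus Q_3,\qquad Q_i=\Lambda\otimes H_i(\Delta;\Z), \]
regarded as a chain complex with zero differential and an integral basis. A choice of integral cycles gives a chain map $\iota\colon Q\to C_*(M_k)$. Let $s\colon C_*(M)\to C_*(M_k)$ be the identity on $C_*(M^\circ)$ and send $e^4$ to the fundamental chain $[\Delta]$.

\begin{lemma}\label{lem:split}
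The map $(s,\iota)\colon C_*(M)\oplus Q\to C_*(M_k)$ is a simple chain equivalence. Its composite with $c_\#$ is chain homotopic to the projection onto $C_*(M)$.
\end{lemma}

\begin{proof}
After an elementary change of basis, $s$ is the inclusion of a based subcomplex with quotient $\Lambda\otimes\bigl(C_*(\Delta,\partial\Delta;\Z)/[\Delta]\bigr)$. The map from $Q$ to this quotient is induced from a chain equivalence over $\Z$, so it is simple. Also $c_\#s$ is the identity, and $c_\#\iota\simeq0$ because $c$ maps $\Delta$ into a ball.
\end{proof}

Choose a complement to $F_0$ in each copy of $H_2(D;\Z)$. This gives $Q_2=F\oplus T$, where $F$ is spanned by the copies of $F_0$ and $T$ by their complements. Use primes for the corresponding modules for $N$. By Lemma~\ref{lem:split} we may regard $f_\#$ as a map
\begin{equation}\label{eq:matrix}
Q_1'\oplus F'\oplus C_*(N)\oplus T'\oplus Q_3'\longrightarrow Q_1\oplus F\oplus C_*(M)\oplus T\oplus Q_3 .
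\end{equation}

\begin{lemma}\label{lem:triangular}
On second homology we have $f_*(F')=F$. The middle block $\varphi=c_\#f_\#s\colon C_*(N)\to C_*(M)$ of \eqref{eq:matrix} is a chain equivalence, and $\tau(\varphi)=\tau(f)$.
\end{lemma}

\begin{proof}
Since $H_1(M)=0=H^3(M)$, we have $H_1(M_k)=Q_1$ and $H^3(M_k)=Q_3^*$, and similarly for $N$. Now $Q_1=H_1(\Pi;\Lambda)=\bigoplus_l\Lambda\otimes H_1(B_l;\Z)$. By \eqref{eq:kurosh}, on the $l$th summand $f_*$ is an invertible integer matrix multiplied by an element of $G$. So $f_*\colon Q_1'\to Q_1$ is a simple isomorphism.

Next, $H^2(M_k)=H^2(M)\oplus F^*\oplus T^*$. By Lemma~\ref{lem:D}(b), the summand $T^*$ is the isomorphic image of
\[ \bigoplus_lH^2(B_l;\Lambda)=\ker\bigl(H^2(\Pi;\Lambda)\to H^2(G;\Lambda)\bigr). \]
The second cohomology of a free product is the sum of that of its factors, and $H^2(\Z;\Lambda)=0$. Every factor of $G'$ other than $\Z$ maps into a conjugate of $G$, so $f^*$ carries this kernel into the corresponding kernel for $\Pi'$. By \eqref{eq:kurosh} it is again given, on each summand, by an invertible integer matrix multiplied by an element of $G$. Thus $f^*$ restricts to a simple isomorphism $T^*\to T'^*$.

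Poincar\'e duality identifies $T^*$ with $F$, by Lemma~\ref{lem:D}(b), and $Q_3^*$ with $Q_1$. Both identifications are given by integer matrices. The formula $f_*(f^*u\cap[N_k])=\pm u\cap[M_k]$ now shows that $f_*$ restricts to a simple isomorphism $F'\to F$, and that $f^*\colon Q_3^*\to Q_3'^*$ is a simple isomorphism.

A chain map out of a free module concentrated in one degree is determined up to homotopy by its effect on homology. A chain map into such a module is determined by its effect on cohomology. Hence the off-diagonal blocks of \eqref{eq:matrix} with source $Q'_1$ or $F'$ are null-homotopic, as are those with target $T$ or $Q_3$. These include all the blocks below the diagonal. So $f_\#$ is homotopic to a triangular map whose diagonal consists of $\varphi$ and four simple isomorphisms. The lemma follows from the five lemma and the additivity of torsion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cancel}]
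Attach $2$-cells to $\Delta\subset N_k$ along the $dk$ standard generators of $\pi_1(\Delta)$. These form a basis of $H_1(\Delta;\Z)$, so the result is simply connected and has the same higher homology as $\Delta$. Then attach $3$-cells along a basis of the sum of the copies of $F_0$, and call the result $\wh\Delta$. Its reduced homology is free and lies in degrees two and three, so it is homotopy equivalent to a wedge of $2$-spheres and $3$-spheres.

We claim that $\partial\Delta=S^3$ is null-homotopic in $\wh\Delta$. An element of $\pi_3$ of such a wedge is zero if it is null-homologous and all cup products $H^2\otimes H^2\to H^4$ vanish in its mapping cone. The first condition is clear. The mapping cone contains $kD$, and restriction to $kD$ is an isomorphism on $H^4$. Each class of degree two restricts to a class annihilating the copies of $F_0$, that is, to one pulled back from $\bigoplus_lH^2(B_l';\Z)$. The second condition therefore follows from Lemma~\ref{lem:D}(b), and this proves the claim.

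Put $\wh N=N^\circ\cup\wh\Delta\supset N_k$. By the claim, the inclusion of $N^\circ$ extends to a map $j\colon N\to\wh N$ with $j(e^4)\subset\wh\Delta$. The chain maps $j_\#$ and $s$, both regarded as maps to $C_*(\wh N;\Lambda)$, differ only on $e^4$, and there by a $4$-cycle of $\wh\Delta$. Since $H_4(\wh\Delta;\Z)=0$, they are chain homotopic.

The restriction of $cf$ to $\Delta$ is trivial on $\pi_1$, by \eqref{eq:kurosh}. It sends the copies of $F_0$ to zero in $H_2(M)=\pi_2(M)$, because $f_*(F')=F$ and $c_*(F)=0$. Hence $cf$ extends to a map $\wh f\colon\wh N\to M$. Set $g=\wh fj$. This induces our identification of $G'$ with $G$, and $g_\#\simeq c_\#f_\#s=\varphi$. By Lemma~\ref{lem:triangular} and Whitehead's theorem, $g$ is a homotopy equivalence with $\tau(g)=\tau(f)$.
\end{proof}

\section{Realising elements of $\Wh(G)$ by smooth $4$-manifolds}

\subsection{Realisation by $h$-cobordisms}\label{ss:hcob}

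We first realise the torsion by a relative $2$-complex. We then pass to an $h$-cobordism by the classical device of placing one thickening inside another; see for example \cite[Section 4]{HJ}. Write $M\vee kK$ for the wedge of $M$ with $k$ copies of $K$.

\begin{lemma}\label{lem:complex}
Let $y\in\Wh(G)$. For all large $k$ the following holds. Given any connected finite complex $M$ and any homomorphism $\theta\colon G\to\pi_1(M)$, there is a complex $Z$, obtained from $M$ by attaching finitely many $1$-cells and $2$-cells, and a homotopy equivalence $p\colon Z\to M\vee kK$ which is the identity on $M$ and has $\tau(p)=\theta_*y$.
\end{lemma}

\begin{proof}
Represent $y$ by $A\in\GL_r(\Z G)$. Let $\Phi$ be the kernel of the retraction $G*\langle\mu_1,\dots,\mu_r\rangle\to G$ that kills the free generators $\mu_j$. It is free on the elements $g\mu_jg^{-1}$, so its abelianisation is $(\Z G)^r$. Choose $R_1,\dots,R_r\in\Phi$ whose images are the rows of $A$. Since $A$ is invertible, each $\mu_j$ is a product of commutators in $\Phi$ modulo the normal closure of the $R_i$. So for all large $k$ there are $u_1,v_1,\dots,u_k,v_k\in\Phi$ such that
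\begin{equation}\label{eq:kill}
\mu_1,\dots,\mu_r\in\langle\!\langle R_1,\dots,R_r,[u_1,v_1],\dots,[u_k,v_k]\rangle\!\rangle .
\end{equation}
Applying $\theta$ gives data of the same kind for $\theta(A)$, with the same $k$. We may therefore assume that $G=\pi_1(M)$ and that $\theta$ is the identity.

Let $K^-$ be $K$ with the cells $[z_1,z_2]$ and $[z_3,z_4]$ removed. Put $Z_0=M\vee kK^-$, and let $\rho_l$ and $\rho'_l$ be the loops $[z_1,z_2]$ and $[z_3,z_4]$ in the $l$th copy of $K^-$. These loops commute in $\pi_1(Z_0)$, since $z_1$ and $z_2$ commute with $z_3$ and $z_4$. Form $Z$ from $Z_0$ by adding $1$-cells $\mu_1,\dots,\mu_r$, and $2$-cells along
\[ R_i\quad(1\leq i\leq r),\qquad \rho_lu_l^{-1},\quad\rho'_lv_l^{-1}\quad(1\leq l\leq k). \]
In $\pi_1(Z)$ we have $[u_l,v_l]=[\rho_l,\rho_l']=1$, so every $\mu_j$ is trivial by \eqref{eq:kill}. The new relations then reduce to $\rho_l=\rho_l'=1$, and so $\pi_1(Z)=\Pi:=\pi_1(M\vee kK)$.

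Let $p$ be the identity on $Z_0$ and send the $\mu_j$ to the basepoint. Represent elements of $\Phi$ by concatenations of edge loops $\gamma\mu_j^{\pm1}\gamma^{-1}$, so that their images contract in the $1$-skeleton of $M$. We can then extend $p$ by sending the cells $R_i$ into this $1$-skeleton, and the other $2k$ cells with degree one onto the cells removed from the copies of $K$. The map $p$ is an isomorphism on $\pi_1$. On chains relative to $Z_0$ it is a based surjection, with kernel
\[ (\Z\Pi)^r\xrightarrow{\ A\ }(\Z\Pi)^r \]
in degrees two and one. Hence $p$ is a homotopy equivalence with torsion $\pm[A]$, where the sign depends only on conventions. Starting with $A^{-1}$ in place of $A$ if necessary gives the result.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
Apply Lemma~\ref{lem:complex} with $y=\ol x$. Let $Y$ be the boundary connected sum of $M\times[0,1]$ with $k$ copies of $V$, formed along $M\times\{1\}$. This is a cobordism from $M$ to $M_k$ with only $1$-handles and $2$-handles, and it collapses to $M\vee kK$.

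Regard $p$ as a map $Z\to Y$. Since $\dim Y=5$, general position lets us realise the $1$-cells of $(Z,M)$, and then its $2$-cells, as the cores of disjoint smooth handles attached inside $Y$ to the collar $M\times[0,\frac12]$. We obtain a cobordism $Y'\subset Y$ from $M$ to a smooth manifold $N$, and a simple homotopy equivalence $Z\to Y'$ under which the inclusion $Y'\to Y$ corresponds to $p$. Let $W$ be the closure of $Y\setminus Y'$.

Turning the handles upside down shows that $N\to Y'$ and $M_k\to Y$ are isomorphisms on $\pi_1$. By van Kampen's theorem so is $W\to Y$, and hence so are the inclusions of both ends of $W$. By excision, $N\to W$ is a homotopy equivalence with torsion $\tau(Y,Y')=\theta_*\ol x$. By duality $M_k\to W$ is a homotopy equivalence too, and its torsion is $\theta_*x$ by (T2).
\end{proof}

\subsection{Splitting off copies of $S^2\times S^2$}

The Borromean rings in $D$ provide a substitute for the Whitney trick. Let $S_r$ denote the connected sum of $r$ copies of $S^2\times S^2$, and let $\lambda$ denote the equivariant intersection form. We form connected sums with $D$ at an interior point of the $0$-handle of $X$, so that $N\#kX\subset N_k$.

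\begin{lemma}\label{lem:whitney}
Let $N$ be a smooth $4$-manifold without boundary, not necessarily compact. Suppose that $a_1,b_1,\dots,a_r,b_r\in\pi_2(N)$ satisfy $\lambda(a_i,b_j)=\delta_{ij}$ and $\lambda(a_i,a_j)=\lambda(b_i,b_j)=0$. Then for some $k$ there is a smooth embedding $S_r^\circ\subset N\#kX$ whose factor spheres $a'_i,b'_i$ satisfy $\lambda(a_i',b_j)=\delta_{ij}$.
\end{lemma}

\begin{proof}
Represent the classes by generically immersed spheres. For each of them $0=\mu+\ol\mu+e$, where $\mu$ is Wall's self-intersection number and $e$ is the normal Euler number. So $e$ is even, and by adding local kinks we may take $e=0$. As $N$ is oriented, it follows that $\mu=0$. Hence all the double points, except for one point in each $a_i\cap b_i$, are paired by Whitney discs.

By boundary twisting and pushing down \cite[Sections 1.3 and 2.5]{FQ}, we make the Whitney discs framed, embedded and disjoint, at the cost of intersections between their interiors and the spheres. By finger moves on the spheres, we split the discs until each has at most one such intersection \cite[Lemma 13]{ST}. Perform the Whitney move on those which have none, and let $k$ be the number that remain.

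Each remaining Whitney disc has a $4$-ball neighbourhood which meets the spheres in three discs. Each of these discs is embedded, and their boundaries form the Borromean rings; see for example \cite{AK}. Use these $k$ balls to form the connected sum with $kX$. In each case replace the three discs by the cores of the $2$-handles of $X$, extended radially. This is possible because the Borromean rings are equivalent to their mirror image. An embedded disc in $B^4$ induces the zero framing on its boundary, so the normal Euler numbers remain zero.

The new spheres $a_i',b_i'$ are embedded with trivial normal bundles, and are disjoint apart from one transverse point in each $a'_i\cap b_i'$. Their neighbourhoods, joined along arcs, form a copy of $S_r^\circ$. Finally, $a_i'-a_i$ is a sum of translates of spheres in the summands $X$, and these pair trivially with the $b_j$.
\end{proof}

By an ambient isotopy, the $k$ balls in this proof can be moved into any prescribed open subset of~$N$.

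\begin{proof}[Proof of Theorem~\ref{thm:B}(a)]
By the stable smoothing theorem \cite[Section 8.6]{FQ}, the manifold $N'=N\#S_r$ has a smooth structure for some $r$. Choose a ball $B^4\subset N$ whose interior contains the site of this connected sum. Apply Lemma~\ref{lem:whitney} to the interior of $B^4\#S_r\subset N'$ and the standard classes $a_i,b_i$ of $S_r$, placing the copies of $X$ away from $S_r^\circ$.

Put $Y=B^4\#kX\subset N_k$. Topological surgery on the spheres $b_i$ in $Y\#S_r$ gives $Y$. Let $Y'$ be the result of smooth surgery on the spheres $a'_i$. Then $Y'\#S_r\cong Y\#S_r$, so $Y'$ is simply connected, as is $Y$. The traces of the two surgeries form a simply connected cobordism from $Y$ to $Y'$, relative to the boundary. It has $r$ $2$-handles and $r$ $3$-handles, with incidence matrix $(\lambda(a_i',b_j))=I$. It is therefore an $h$-cobordism, and so a topological product by Freedman's theorem \cite[Theorem 7.1A]{FQ}.

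Hence $N_k$ is homeomorphic to the manifold obtained from it by replacing $Y$ with $Y'$. That manifold is the result of smooth surgery on the smooth manifold $N'_k$. Adding further copies of $D$ preserves smoothability.
\end{proof}

\subsection{Realisation by surgery}

Recall that $\varrho\pi(x)$ is the class of a hyperbolic form whose basis has been changed by a matrix of torsion $x$. Thus changing the basis of a simple form by $\pm x\in\mathcal J_4(G)$ adds the element $\varrho\pi(x)$, of order at most two, to its class. In particular the simple surgery obstruction of a homotopy equivalence $h$ is $\varrho\pi(\tau(h))$; see \cite[Section 3.2]{NNP}.

\begin{proposition}\label{prop:surgery}
Let $M$ be a smooth $4$-manifold with fundamental group $G$, and let $x\in\Wh(G)$. The following are equivalent.
\begin{enumerate}
\item[(i)] $x\in(\varrho\pi)^{-1}(\im\sigma_{\mathrm s})$.
\item[(ii)] For some $k$ there is a smooth $4$-manifold $N$ and a homotopy equivalence $N\to M_k$ with torsion~$x$.
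\end{enumerate}
\end{proposition}

\begin{proof}
(i)$\Rightarrow$(ii). Attach $2$-cells and $3$-cells to $M$, away from a ball, to obtain a finite complex $Z$ with a deformation retraction $Z\to M$ of torsion $x$ \cite{Co73}. Since $x+\ol x=0$, this is a simple Poincar\'e complex. Choose a smooth degree one normal map to $M$ with obstruction $\varrho\pi(x)$. Regarded as a normal map to $Z$, it has the same surgery kernel with the basis changed by $\pm x$. Its simple surgery obstruction therefore vanishes.

By the stable surgery theorem of Cappell--Shaneson \cite[Theorem 2.1]{CS}, this vanishing implies that for some $r$ there is a smooth manifold $N'$ and a simple homotopy equivalence $N'\to Z\#S_r$. We obtain a homotopy equivalence $h\colon N'\to M\#S_r$ of degree one and torsion $x$. Let $a_i,b_i\in\pi_2(N')$ correspond under $h$ to the standard classes of $S_r$. By Lemma~\ref{lem:whitney}, for some $k$ there is a diffeomorphism $N'_k\cong N\#S_r$, with $N$ smooth, whose factor spheres $a_i'$ satisfy $\lambda(a_i',b_j)=\delta_{ij}$. By Lemma~\ref{lem:extend}, $h$ extends to $h_k\colon N'_k\to M_k\#S_r$ with torsion $x$.

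Attach $3$-cells to $N'_k$ along all the $a_i'$ and $b_i$, and to $M_k\#S_r$ along their images. Then $h_k$ extends to a homotopy equivalence $J'\to J$ between the resulting complexes, still with torsion $x$.

Attaching only the cells for the $b_i$ to $M_k\#S_r$ gives a spine of the trace of a surgery, which is simple homotopy equivalent to $M_k\vee rS^2$. The cells for the $a'_i$ have incidence matrix $(\lambda(a_i',b_j))=I$ with these $2$-spheres. Hence $J\she M_k$, compatibly with fundamental groups. The same argument for $N\#S_r$, attaching the cells for the $a_i'$ first, gives $N\she J'$. The composite $N\to J'\to J\to M_k$ has torsion $x$.

(ii)$\Rightarrow$(i). By (T1) we have $x\in\mathcal J_4(G)$. The normal invariant $\eta\colon M_k\to\mathrm{G/O}$ of the homotopy equivalence has simple surgery obstruction $\varrho\pi(x)\in L_4^{\mathrm s}(\Z[\pi_1M_k])$. Since $\pi_3(\mathrm{G/O})=0$, the map $\eta$ factors through the pinch map to $M\vee(\#^kD)$. So it is the connected sum of normal invariants $\eta_1$ of $M$ and $\eta_2$ of $\#^kD$. Applying $c_*$ gives
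\[ \varrho\pi(x)=\sigma_{\mathrm s}(\eta_1)+n[E_8]\in L^{\mathrm s}_4(\Z G), \]
where $8n$ is the signature of the source of $\eta_2$. This source is smooth, and is spin because $D$ is. By Rochlin's theorem $n$ is even. Taking the connected sum of $\eta_1$ with $|n|/2$ copies of the normal map from a suitably oriented $K3$ surface to $S^4$ shows that $\varrho\pi(x)\in\im\sigma_{\mathrm s}$.
\end{proof}

\section{Smooth simple homotopy manifold sets}

We now combine cancellation with realisation.

\begin{proof}[Proof of Theorem~\ref{thm:C}]
The maps $N\mapsto N\#D$ are well defined on all three sets. For simple homotopy equivalences this is Lemma~\ref{lem:extend}, and an $h$-cobordism can be summed with $D\times[0,1]$ along an arc.

By Lemma~\ref{lem:extend} and Theorem~\ref{thm:cancel}, the groups $\hAut(M_k)$ and $\hAut(M)$ have the same orbits on $\Wh(G)$. By (T3), each $t_{M_k}$ is therefore an injection $\Mh(M_k)\to\Wh(G)/\hAut(M)$. These injections commute with stabilisation by Lemma~\ref{lem:extend}, so the stabilisation maps are injective. The union of their images is $(\varrho\pi)^{-1}(\im\sigma_{\mathrm s})/\hAut(M)$, by Proposition~\ref{prop:surgery}. The union of the images of the subsets $\Mc(M_k)$ is $q(\mathcal I_4(G))$, by (T2) and Theorem~\ref{thm:D}.

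By (T2), the orbit $\pi(t_{M_k}(N))$ is an invariant of $h$-cobordism. It defines a surjection from the third colimit to $\varrho^{-1}(\im\sigma_{\mathrm s})/\hAut(M)$. Suppose that $N$ and $N'$ are homotopy equivalent to $M_k$ and have the same image. By the composition formula, some homotopy equivalence $N'\to N$ has torsion of the form $\ol x-x$. Theorem~\ref{thm:D} gives an $h$-cobordism $(W;N_l,N'')$ with torsion $x$, for some $l$. Then $N'_l$ and $N''$ both map to $N_l$ with torsion $\ol x-x$, so $N'_l\she N''$ by (T3). Hence $N$ and $N'$ agree in the colimit.
\end{proof}

\part{The manifolds $S^1\times L$ and $P\times[0,1]$}\label{p:examples}

\section{The proof of Theorem~\ref{thm:A} and Corollary~\ref{cor:lens}}\label{s:lens}

Let $M=S^1\times L$ and $G=C_\infty\times C_m$, and let $t$ generate $C_\infty$. Hypothesis~\ref{hyp} holds for every $d\geq 4$. We use the following results, which can be found in \cite[Section 1.4]{NNP}.
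\begin{enumerate}
\item[(L1)] We have $\Wh(G)\cong\Wh(C_m)\oplus\widetilde K_0(\Z C_m)\oplus NK_1(\Z C_m)^2$. The last two summands come from $\Z C_m[t]$ and $\Z C_m[t^{-1}]$, and the involution exchanges them.
\item[(L2)] If $m$ is not square-free then $NK_1(\Z C_m)\neq0$. If $m$ is square-free then $\mathcal J_4(G)$ is finite.
\item[(L3)] Every homotopy automorphism of $M$ is simple.
\item[(L4)] The map $L_5^{\mathrm h}(\Z G)\to\mathcal J_4(G)/\mathcal I_4(G)$ is onto, so that $\varrho=0$.
\end{enumerate}

For a ring $R$ and $n\geq1$, let $V_n$ be the endomorphism of $NK_1(R)$ induced by $t\mapsto t^n$. The next lemma is the core of Farrell's argument in \cite{Fa}.

\begin{lemma}\label{lem:farrell}
If $0\neq x\in NK_1(R)$, then the set $\{V_nx\mid n\geq1\}$ is infinite.
\end{lemma}

\begin{proof}
Let $F_n$ be the transfer for $R[t^n]\subset R[t]$, so that $F_nV_n$ is multiplication by $n$. Every element of $NK_1(R)$ has the form $[1-t\nu]$ with $\nu$ a nilpotent matrix, and $F_n[1-t\nu]=[1-t\nu^n]$. So each element is killed by $F_n$ for all large $n$. If the set were finite, we would have $nx=F_nV_nx=0$ for all large $n$. Two consecutive values of $n$ would then give $x=0$.
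\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
By (L2) we can choose a nonzero element $x$ in the summand $NK_1(\Z C_m)$ of $\Wh(G)$ that comes from $\Z C_m[t]$. Fix $k\geq k(x)$. Let $\theta_n\colon G\to G$ fix $C_m$ and send $t$ to $t^n$, so that $(\theta_n)_*x=V_nx$. For every $n\geq1$, Theorem~\ref{thm:D} gives a smooth $h$-cobordism $(W^{(n)};M_k,N^{(n)})$ with torsion $V_nx$. By (T2), the induced homotopy equivalence $N^{(n)}\to M_k$ has torsion
\[ y_n=\ol{V_nx}-V_nx . \]
By (L1) the element $y_n$ determines $V_nx$. So there are infinitely many distinct $y_n$, by Lemma~\ref{lem:farrell}.

Suppose that $N^{(i)}\she N^{(j)}$. By (T3), $y_j=f_*y_i+\tau(f)$ for some $f\in\hAut(M_k)$. By Theorem~\ref{thm:cancel}, $y_j=g_*y_i+\tau(g)$ for some $g\in\hAut(M)$, and $\tau(g)=0$ by (L3). So $y_i$ and $y_j$ lie in the same orbit of the finite group $\Aut(G)$. It follows that the $N^{(n)}$ represent infinitely many simple homotopy types.

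Finally, $M$ and $D$ are stably parallelisable, and this property is preserved by connected sums and by $h$-cobordisms.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lens}]
By (L4), the first two colimits in Theorem~\ref{thm:C} are $q(\mathcal I_4(G))$ and $\mathcal J_4(G)/\hAut(M)$. By \cite[Theorem B]{NNP} and (L4), these are also the topological manifold sets of $M$. If $m$ is square-free they are finite, so the increasing unions are attained at a finite stage. Otherwise, for large $k$, all the sets concerned are infinite by Theorem~\ref{thm:A}, and they are countable because $\Wh(G)$ is. The last assertion now follows from \cite[Theorem C]{NNP}.
\end{proof}

\section{The proof of Theorem~\ref{thm:E}}

In this section $G=\pi_1(P)$ is the binary icosahedral group and $M=P\times[0,1]$. Up to conjugacy there are two irreducible representations $\alpha\colon G\to SU(2)$. For each, the adjoint representation $\ad\alpha$ factors through an embedding $A_5\to SO(3)$, and $H^*(P;\ad\alpha)=0$. Let $\varepsilon\colon\Z G\to\Z$ be the augmentation, and define
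\[ \sgn_\alpha\colon\Wh(G)\to\{\pm1\},\qquad [A]\mapsto\sgn\bigl(\det(\ad\alpha)(A)\cdot\det\varepsilon(A)\bigr). \]
This is well defined, since it takes the value $1$ on $\pm G$. Signs of this kind were introduced by Rothaus \cite{Ro} to obstruct the realisation of torsion by $1$-cells and $2$-cells. Kupers and Powell \cite{KP} used his results to rule out the standard construction of $h$-cobordisms. We show that over $M$ one such sign obstructs all smooth $h$-cobordisms.

\subsection{Two algebraic lemmas}

The first is a variant of Rothaus's example for dihedral groups.

\begin{lemma}\label{lem:unit}
There is an $x\in\Wh(G)$ with $\sgn_\alpha(x)=-1$ for both choices of $\alpha$.
\end{lemma}

\begin{proof}
Let $H=\langle g,h\mid g^5,h^2,(hg)^2\rangle\leq A_5$. The element $v=g+g^{-1}-1$ is a central unit of $\Z H$, with inverse $g^2+g^{-2}-1$. We have $v^3=1+2w$, where
\[ w=3(g+g^{-1})-(g^2+g^{-2})-4,\qquad \varepsilon(w)=0. \]
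Write $v^{-3}=1+2w'$. Then $u=1+(1+h)w$ is a unit of augmentation one, with inverse $1+(1+h)w'$.

In $\ad\alpha$ the element $g$ is a rotation through an angle $\vartheta$ of order five. On its axis, $u$ acts as $1$. On the perpendicular plane $h$ is a reflection, so $u$ has eigenvalues $1$ and $(2\cos\vartheta-1)^3$. Hence $\det(\ad\alpha)(u)<0$.

It remains to lift $[u]$ to $K_1(\Z\widetilde H)$, where $\widetilde H\leq G$ is the preimage of $H$. Let $z\in \widetilde H$ be the central involution. The ring $\Z\widetilde H$ is the pullback of $\Z H$ and $\Z\widetilde H/(1+z)$ over $\F_2H\cong\F_2C_2\times M_2(\F_4)$. The image of $u$ in $\F_2C_2$ is $1$. Its image in $K_1(M_2(\F_4))\cong\Z/3$ is trivial, because $u^2\equiv1$ modulo $2$. So $[u]$ lifts by the Mayer--Vietoris sequence \cite[Theorem 3.3]{Mi}. Take $x$ to be the image of a lift.
\end{proof}

Let $E$ be a real vector space with a nondegenerate symmetric form of signature zero. Its maximal positive subspaces form a contractible space, so an orientation of one of them, $E^+$, orients them all. A lagrangian projects isomorphically onto $E^+$, so a basis of a lagrangian determines such an orientation.

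\begin{lemma}\label{lem:lagrangian}
Bases of two complementary lagrangians determine the same orientation of $E^+$ if and only if the matrix of pairings between them has positive determinant.
\end{lemma}

\begin{proof}
The lagrangians are the graphs of anti-isometries $\phi,\phi'\colon E^+\to E^-$. For the bases lying over a fixed orthonormal basis of $E^+$, the matrix of pairings is $1-\phi^{-1}\phi'$. Here $\phi^{-1}\phi'$ is orthogonal and does not have $1$ as an eigenvalue, so the determinant is positive. The general case follows by a change of bases.
\end{proof}

\subsection{The sign of a flat connection}

We use the following facts about instanton Floer homology with rational coefficients. The two representations $\alpha$ form a basis of $I_*(P)$ and lie in different degrees \cite{FS}. A smooth integral homology cobordism $Y$ from $P$ to $P$ induces a degree preserving endomorphism $I(Y)$, which counts instantons of index zero with signs. There is a homomorphism $\delta\colon I_*(P)\to\Q$ such that $\delta\circ I(Y)=\delta$ for every such $Y$, and $\delta\neq0$ for one orientation of $P$; see \cite{Fr} and \cite[Chapter 7]{Do02}. Fix that orientation, and fix $\alpha$ with $\delta(\alpha)\neq0$. Then
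\begin{equation}\label{eq:fixed}
I(Y)\alpha=\alpha\quad\text{for every such }Y.
\end{equation}

Let $(W;M,N)$ be a smooth $h$-cobordism, and let $Y$ be $M$ or $N$, with cylindrical ends attached. For a connection $B$, write $\mathcal D_B=d_B^*\oplus d_B^+$ for the deformation operator. The inclusions of the two ends of $Y$ are homotopic homotopy equivalences. So up to gauge there is exactly one flat connection $B_\alpha$ on $Y$ with limit $\alpha$ at both ends. The operator $\mathcal D_{B_\alpha}$ is invertible, because $H^*(Y;\ad\alpha)=0$. An instanton with the same limits and the same index as $B_\alpha$ has the same energy, and so is flat. The moduli space computing $I(Y)\alpha$ is thus the single regular point $B_\alpha$. If $\epsilon(Y)$ denotes its sign, then
\begin{equation}\label{eq:sign}
I(Y)\alpha=\epsilon(Y)\alpha .
\end{equation}

\begin{proposition}\label{prop:sign}
We have $\epsilon(N)=\sgn_\alpha(\tau(W,M))\,\epsilon(M)$.
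\end{proposition}

\begin{proof}
Choose a handle decomposition of $W$ with $r$ $2$-handles, $r$ $3$-handles and no others \cite[Section 7.1]{FQ}, and let $J$ be the middle level. As $W$ is spin, we have
\[ M\#S_r\cong J\cong N\#S_r \]
relative to the boundary. The belt spheres $b_i$ of the $2$-handles are factor spheres in the first decomposition, and the attaching spheres $a_i$ of the $3$-handles are factor spheres in the second. The matrix $A=(\lambda(a_i,b_j))$ represents $\pm\tau(W,M)$.

For the flat connection on $J$ with holonomy $\alpha$, the deformation operator has zero kernel and has cokernel $H^+(J;\ad\alpha)$. We recall how its determinant line is oriented \cite{Do87}, \cite[Section 5.4]{Do02}. One glues on, at the two ends, a fixed path from $\alpha$ to the trivial connection and its reverse. One then deforms the result to the trivial connection, where the determinant line is oriented by an orientation $o$ of $H^+(J;\R)$ through the space $H^+(J;\R)\otimes\mathfrak{su}(2)$. This gives an orientation $\omega(o)$ of $H^+(J;\ad\alpha)$. It does not depend on the metric, and $\omega(-o)=-\omega(o)$ because $\dim\mathfrak{su}(2)$ is odd. The same procedure on $Y$ defines $\epsilon(Y)$.

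Now write $J=Y\#S_r$, with $Y=M$ or $N$, and stretch the neck. Let $B$ be a connection on $Y$ that is trivial near the neck, and extend it trivially over $S_r$ to $B'$. Linear gluing \cite[Section 3.3]{Do02} gives an isomorphism
\[ \det\mathcal D_{B'}\cong\det\mathcal D_B\otimes\det\bigl(H^+(S_r;\R)\otimes\mathfrak{su}(2)\bigr)^* . \]
Up to a positive factor it is continuous in $B$, commutes with gluing at the ends, and is independent of the trivialisation, since $SU(2)$ is connected. When $B$ is $B_\alpha$ or is trivial, it is given by the Mayer--Vietoris identification of the cokernels. Following the deformation from $B_\alpha$ to the trivial connection therefore gives
\begin{equation}\label{eq:glue}
\omega(o)=\kappa_r\,\epsilon(Y)\,(o\otimes\mathfrak{su}(2)).
\end{equation}
Here $o\otimes\mathfrak{su}(2)$ is the product orientation of the maximal positive subspace $H^+(S_r;\R)\otimes\mathfrak{su}(2)$ of $H^2(J;\ad\alpha)$, and $\kappa_r$ is a sign depending only on $r$ and on conventions.

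The spheres $a_i$ and the spheres $b_i$ give based lagrangians in $H^2(J;\R)$, and hence orientations $o_a$ and $o_b$ of $H^+(J;\R)$. Tensored with an oriented orthonormal basis of $\mathfrak{su}(2)$, they also give based lagrangians in $H^2(J;\ad\alpha)$, and hence orientations $O_a$ and $O_b$ of $H^+(J;\ad\alpha)$. The two cases of \eqref{eq:glue} read
\[ \omega(o_b)=\kappa_r\,\epsilon(M)\,O_b,\qquad\omega(o_a)=\kappa_r\,\epsilon(N)\,O_a . \]
The matrices of pairings between the lagrangians are $\varepsilon(A)$ and $(\ad\alpha)(A)$. By Lemma~\ref{lem:lagrangian},
\[ o_a=\sgn\det\varepsilon(A)\cdot o_b,\qquad O_a=\sgn\det(\ad\alpha)(A)\cdot O_b . \]
Comparing these four equations gives $\epsilon(N)=\sgn_\alpha([A])\,\epsilon(M)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:E}]
For any smooth $h$-cobordism $(W;M,N)$, equations \eqref{eq:fixed} and \eqref{eq:sign} give $\epsilon(M)=\epsilon(N)=1$. So $\sgn_\alpha(\tau(W,M))=1$ by Proposition~\ref{prop:sign}. The element $x$ of Lemma~\ref{lem:unit} is therefore not realised.
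\end{proof}

\end{document}
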